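\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Recurrence of partial cotangent sums]{Recurrence and local times of partial sums of the cotangent function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pour tout irrationnel $\alpha$, l'application $(x,y)\mapsto(x+\alpha,y+\cot\pi x)$ est conservative et ergodique. Ce r\'esultat s'\'etend \`a tout syst\`eme ergodique. Lorsque $x$ et $\alpha$ sont al\'eatoires, le nombre de visites des $N$ premi\`eres sommes partielles dans un intervalle, divis\'e par $\log N$, suit \`a la limite une loi exponentielle.

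For every irrational $\alpha$, the map $(x,y)\mapsto(x+\alpha,y+\cot\pi x)$ is conservative and ergodic. This extends to arbitrary ergodic systems. When $x$ and $\alpha$ are random, the number of $n\le N$ for which $\sum_{j\le n}\cot\pi(x+j\alpha)$ lies in a given interval, divided by $\log N$, has an exponential limit law.
\end{abstract}

\maketitle

\section{Introduction}

The sums of a function $f$ on $\T=\R/\Z$ along a progression $x+j\alpha$ can be viewed as a deterministic walk on the line, generated by the cylinder map
\begin{equation}\label{eq:cyl}
(x,y)\longmapsto(x+\alpha,\ y+f(x)),\qquad (x,y)\in\T\times\R .
\end{equation}
The classical case is $f=\1_{[0,1/2)}-\1_{[1/2,1)}$. Here the map is ergodic on $\T\times\Z$ for all irrational $\alpha$ \cite{CK}, and for quadratic $\alpha$ the walk makes about $N/\sqrt{\log N}$ visits to the origin in $N$ steps \cite{AK,ADDS}. Ergodicity is also known for functions with logarithmic singularities, see \cite{FL}. In these examples $f$ is integrable with mean zero, so that recurrence follows from a general theorem of Atkinson \cite{At}.

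That theorem does not apply to the cotangent, that is, to the sums
\[
S_n=S_n(x,\alpha):=\sum_{j=1}^{n}\cot\pi(x+j\alpha).
\]
Their size has been studied from several sides. In connection with the Kashaev invariant, Bettin and Drappeau \cite{BD} obtained a reciprocity formula for $C_\ell(a/q):=q^{-1}S_\ell(0,a/q)$, and bounded it in terms of the continued fraction of $a/q$. Sinai and Ulcigrai \cite{SU} proved that $S_n/n$ has a limit law when $x$ and $\alpha$ are random, and Knill \cite{Kn} described the self-similarity of $S_n/n$ at the golden ratio.

We are concerned with the behaviour of $S_n$ at unit scale, on which these results give no information. Do the sums keep returning to a bounded interval, and if so, how often? Dolgopyat and Fayad \cite[Question~32]{DF} asked whether \eqref{eq:cyl} can be ergodic for a smooth function with power-like singularities. Berk and Kotlewski \cite{BK} showed that for $f(x)=(1-x)^{-\gamma}-x^{-\gamma}$ with $\gamma>1$ it is typically dissipative. The simple pole is the critical case, and we settle it for all irrational rotations.

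Let $\mathcal F$ be the set of $1$-periodic real functions $f$ such that $f(x)-\cot\pi x$ is Lipschitz on $(0,1)$. Up to scaling, it contains the case $\gamma=1$ above and the functions considered in \cite{SU}.

\begin{theo}\label{th:rot}
For every irrational $\alpha$ and every $f\in\mathcal F$, the map \eqref{eq:cyl} is conservative and ergodic for Lebesgue measure.
\end{theo}

By Hopf's ratio theorem, it follows that for almost all $x$ the sequence $(S_n)$ is dense in $\R$, and its numbers of visits to two bounded intervals are asymptotically proportional to their lengths. The rotation in fact plays no special role.

\begin{theo}\label{th:gen}
Let $T$ be an invertible ergodic measure-preserving map of a standard probability space $(\Omega,\mu)$. Let $\vartheta:\Omega\to\T$ be measurable, and let $\rho$ be the density of the absolutely continuous part of its law. Let $f\in\mathcal F$ and let $\beta\in L^1(\mu)$ be real. Then, for almost every $x$ with $\rho(x)>0$, the map
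\[
(\omega,y)\longmapsto\big(T\omega,\ y+f(x-\vartheta(\omega))+\beta(\omega)\big)
\]
of $\Omega\times\R$ is conservative and ergodic.
\end{theo}

Theorem~\ref{th:rot} is the case $T\omega=\omega-\alpha$, $\vartheta(\omega)=\omega$, $\beta=0$, in which all values of $x$ give isomorphic maps.

When $\alpha$ is also random, we can count the returns. Let $\PP$ and $\E$ refer to the uniform measure on $(x,\alpha)\in\T^2$.

\begin{theo}\label{th:exp}
For every bounded interval $J$ of positive length and every $t>0$,
\[
\lim_{N\to\infty}\PP\Big(\#\{n\le N: S_n\in J\}>t\,\frac{|J|}{\pi}\log N\Big)=e^{-t}.
\]
\end{theo}

\begin{theo}\label{th:kh}
Let $y\in\R$ and let $\psi$ be positive and non-increasing. The inequality $|S_n-y|\le\psi(n)$ has infinitely many solutions for almost all $(x,\alpha)$ if $\sum\psi(n)/n=\infty$, and for almost no $(x,\alpha)$ otherwise.
\end{theo}

\begin{remark}
Theorem~\ref{th:exp} is, with the same constant, the law of Kallianpur and Robbins for sums of independent Cauchy variables \cite{KR,DK}. The usual proofs rest on the Markov property, whereas here two consecutive terms determine all the others.
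\end{remark}

\begin{remark}
We do not prove Theorem~\ref{th:exp} for an individual $\alpha$, and none of our results covers the single starting point $x=0$. For the sums $C_\ell(a/q)$ we obtain a statement on increments, Corollary~\ref{cor:rat}.
\end{remark}

\section{An independence formula}

\subsection{Main formula}

For $h>0$ let $P_h(y):=h/(\pi(h^2+y^2))$, so that $P_h*P_{h'}=P_{h+h'}$. We define $S_n$ for all $n\in\Z$ by $S_0=0$ and $S_n-S_{n-1}=\cot\pi(x+n\alpha)$. These increments are stationary under $\PP$.

When all $t_j$ have the same sign, the following identity is classical and needs only the average over $x$ (see \cite{Le}, \cite{AW} and \cite[Proposition~2.1]{NN}). The average over $\alpha$ allows one change of sign.

\begin{prop}\label{prop:ind}
If the real sequence $t_1,\dots,t_n$ changes sign at most once, zeros being ignored, then
\[
\E\exp\Big(i\sum_{j}t_j\cot\pi(x+j\alpha)\Big)=\exp\Big(-\sum_j|t_j|\Big).
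\]
In particular $S_n-S_m$ has density $P_{n-m}$ for $m<n$, and it is independent of $S_{n'}-S_{m'}$ if $n\le m'\le n'$.
\end{prop}

\begin{proof}
Choose $p(j)=\pm(2j-2m-1)$, with $m\in\Z$, such that $t_jp(j)\le0$ for all $j$. The imaginary parts of $z$ and $\cot\pi z$ have opposite signs. Hence
\[
z\longmapsto\exp\Big(i\sum_jt_j\cot\pi(x+j\alpha+p(j)z)\Big)
\]
is bounded, holomorphic and $1$-periodic in $\Im z>0$. Its mean over $[0,1]$ thus equals its limit at $i\infty$, which is $\exp(-\sum|t_j|)$. For real $z$, adding $p(j)z$ amounts to translating $(x,\alpha)$, and this preserves $\PP$.
\end{proof}

\subsection{Lemmas}

By Proposition~\ref{prop:ind}, for $0\le m\le n$ we have
\begin{equation}\label{eq:cond}
\E P_H(S_n)=\frac1{\pi(H+n)},\qquad \E\big(P_H(S_n)\mid S_m\big)\le\frac1{\pi(H+n-m)}.
\end{equation}

\begin{lemma}\label{lem:two}
Let $H\ge1$ and $N\ge2$.
\begin{enumerate}
\item[(a)] For integers $m$ and $L\ge1$, the sum $\sum_{|j|\le N}P_H(S_{m+jL}-S_m)$ has $L^2(\PP)$-norm $O(H^{-1}+L^{-1}\log N)$.
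\item[(b)] If $z\ge2$ and $z'/z\to\infty$, then $z^{-1}\sum_{1\le n\le He^{z'}}P_H(S_n)\to\infty$ in probability, uniformly in $H$.
\item[(c)] If $g\in L^1\cap L^\infty$ is real and $\int g=0$, then $\E(\sum_{n=1}^Ng(S_n))^2=o(\log^2N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), treat $j\ge0$ and $j<0$ separately, expand the square and use \eqref{eq:cond}, which holds equally in reversed time.

For (b) we use the weights of Chung and Erd\H os \cite{CE}. Let $a_n=1/\log(n/H)$ and $Z=\sum a_nP_H(S_n)$, summed over $He^z<n\le He^{z'}$. Then $\E Z=\pi^{-1}\log(z'/z)+O(1)$. Since
\[
\sum_{n>m}a_n\Big(\frac1{H+n-m}-\frac1{H+n}\Big)\le a_m\log\Big(1+\frac mH\Big)\ll1,
\]
\eqref{eq:cond} gives $\Var Z\ll\E Z$. So $Z\to\infty$ in probability, and (b) follows from $a_n\le1/z$.

In (c), the diagonal contributes $O(\log N)$ and the remaining terms contribute
\[
\ll\log N\int|g(y)|\sum_{k\le N}|P_k*g(y)|\,dy.
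\]
The functions $kP_k*g$ are uniformly bounded and tend to $0$ pointwise, so dominated convergence applies.
\end{proof}

\subsection{Proof of Theorem~\ref{th:kh}}

The event $E_n=\{|S_n-y|\le\psi(n)\}$ has probability at most $2\psi(n)/(\pi n)$, which settles the convergent case.

In the divergent case we may replace $\psi(n)$ by $\min(\psi(n),1/\log2n)$. Indeed, the series still diverges, since if $\psi(n)>1/\log2n$ then the terms between $\sqrt n$ and $n$ contribute $\gg1$. Now $\PP(E_n)=2\psi(n)/(\pi n)+O(n^{-3})$, and $\PP(E_n\mid E_m)\le2\psi(n)/(\pi(n-m))$ for $m<n$. Moreover
\[
\sum_{n>m}\psi(n)\Big(\frac1{n-m}-\frac1n\Big)\ll\psi(m)\log2m\ll1.
\]
Thus $Z_N=\sum_{n\le N}\1_{E_n}$ satisfies $\Var Z_N\ll\E Z_N\to\infty$. Being monotone, $Z_N$ tends to infinity almost surely. \qed

\section{Proof of Theorem~\ref{th:gen}}

We treat all $x$ together. Let $X=\Omega\times\T$ and $X_+=\Omega\times\{\rho>0\}$. For $\xi=(\omega,x)$ put
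\[
T\xi=(T\omega,x),\qquad \varphi(\xi)=f(x-\vartheta(\omega))+\beta(\omega),\qquad T_\varphi(\xi,y)=(T\xi,y+\varphi(\xi)).
\]
Write $\varphi_n=\sum_{0\le j<n}\varphi\circ T^j=\gamma_n+R_n$, where
\[
\gamma_n(\xi)=\sum_{0\le j<n}\cot\pi(x-\vartheta(T^j\omega)).
\]
By Birkhoff's theorem, $R_n/n$ converges almost everywhere to a function of $x$. We refer to \cite{Aa} for Hopf's criterion for conservativity and for his ratio theorem.

\subsection{Recurrence}

The counting argument in the next proof is adapted from Schmidt's recurrence criterion, see \cite{Sc}.

\begin{lemma}\label{lem:rec}
The map $T_\varphi$ is conservative on $X_+\times\R$.
\end{lemma}

\begin{proof}
For almost all $\omega$, the function $\gamma_n(\omega,z)/n$ converges in $\Im z>0$ to $G(z)=\int\cot\pi(z-\vartheta)\,d\mu$. By Fatou's theorem, $G$ has finite boundary values almost everywhere, with imaginary part $-\rho(x)$. For $\eta>0$ and $b_0\in\R$, the periodic holomorphic functions $(\gamma_n/n+b_0-i\eta)^{-1}$ are bounded by $1/\eta$, so their boundary values converge weak-$*$. Take imaginary parts, and approximate $\lim R_n/n$ by simple functions. We find that, for all $a\in L^\infty(\T)$,
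\begin{equation}\label{eq:weak}
\lim_{n\to\infty}\int_Xa(x)P_\eta(\varphi_n/n)=\int_\T a(x)P_{\eta+\rho(x)}(b(x))\,dx,
\end{equation}
where $b=\Re G+\lim R_n/n$. The convergence is locally uniform in $\eta$, by equicontinuity.

Fix $\eps>0$. Let $A=\{\xi:|\varphi_n(\xi)|\ge\eps\text{ for all }n\ge1\}$, and let $a(x)$ be the $\mu$-measure of its fibre over $x$. The values $\varphi_n(\xi)$ at the times when $T^n\xi\in A$ are $\eps$-separated. Hence, for $K,M\ge1$,
\[
\sum_{M\le n\le KM}\int_X\1_A(T^n\xi)P_M(\varphi_n)\le1+1/\eps.
\]
Fix $K$ and let $M\to\infty$. For fixed $j$ we have
\[
\int_X|P_M(\varphi_{n+j})-P_M(\varphi_n)|\le\frac1M\int_X\min\Big(1,\frac{|\varphi_j|}M\Big)=o\Big(\frac1M\Big).
\]
So $\1_A(T^n\xi)$ may be replaced by $\1_A(T^{n+j}\xi)$ at a total cost $o(1)$. Averaging over $j$ and using the mean ergodic theorem, we may replace it by $a(x)$. Since $P_M(\varphi_n)=n^{-1}P_{M/n}(\varphi_n/n)$, \eqref{eq:weak} yields
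\[
\int_1^K\int_\T a(x)P_{1/t+\rho(x)}(b(x))\,dx\,\frac{dt}t\le1+1/\eps.
\]
As $K$ is arbitrary, $a=0$ almost everywhere on $\{\rho>0\}$.

Applying this successively with $\eps=\frac12,\frac14,\dots$, we see that $|\varphi_n|\le1$ infinitely often, almost everywhere on $X_+$. The positive integrable function $e^{-|y|}$ therefore has divergent ergodic sums, and conservativity follows.
\end{proof}

\subsection{Ergodicity}

All terms of $\gamma_n$ decrease with $x$. We can therefore move the endpoint of the walk by a prescribed amount, while moving no earlier point by much more.

\begin{lemma}\label{lem:erg}
A bounded $T_\varphi$-invariant function $F$ on $X_+\times\R$ depends only on $x$.
\end{lemma}

\begin{proof}
Extend $F$ by zero to $X\times\R$. It is enough to show that $F$ does not depend on $y$. After a convolution in $y$, we may assume that $F$ is Lipschitz in $y$, and that for almost all $\xi$ the invariance holds for every $y$. Fix $y_0\in\R$ and $0<r\le\frac12$.

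On each arc between consecutive poles, $\gamma_n(\omega,\cdot)$ decreases from $+\infty$ to $-\infty$. So there is a unique $\xi'=(\omega,x')$, with $x'$ in the same arc as $x$, such that $\gamma_n(\xi')=\gamma_n(\xi)+r$. For each $n$, the map $\xi\mapsto\xi'$ is a bijection. Between $x$ and $x'$, every term and every partial sum of $\gamma_n$ varies by at most $r$. Since $\log(1+u^2)$ is $1$-Lipschitz, the quantity $D_n:=-\partial_x\gamma_n=\pi\sum(1+\cot^2)$ varies by a factor at most $e$. Thus
\begin{equation}\label{eq:jac}
e^{-1}\le dx'/dx\le e,\qquad|x'-x|\le e/D_n(\xi).
\end{equation}

Let $\mathcal N_n(R)=\#\{0\le m\le n:|\varphi_m|\le R\}$. For $\delta>0$ and integers $K,n\ge1$ define
\begin{align*}
B_n&=\{|\varphi_n|\le1,\ \mathcal N_n(5)\le K,\ D_n\ge n/\delta\},\\
B'_n&=\{|\varphi_n|\le2,\ \mathcal N_n(4)\le K\}\supset B_n.
\end{align*}
If $\xi\in B_n$, then $|x'-x|\le e\delta/n$, so $R_m(\xi')-R_m(\xi)\ll\delta$ for $m\le n$. Hence $\xi'\in B'_n$ if $\delta$ is small. We also have, for almost all $\xi$,
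\begin{equation}\label{eq:marg}
\sum_n\1_{B'_n}(\xi)\le K,\qquad\sum_n\1_{B'_n}(T^{-n}\xi)\le K.
\end{equation}
The first bound is clear. For the second, if $n'\le n$ both contribute, then $|\varphi_{n-n'}(T^{-n}\xi)|\le4$. So there are at most $K$ such $n'$ for each contributing $n$.

Let $\|\cdot\|$ be the supremum norm on $[y_0-2,y_0+2]$. For $\xi\in B_n$, invariance gives
\begin{align*}
F(T^n\xi,\,y_0+\varphi_n(\xi))&=F(\xi,y_0),\\
F(T^n\xi',\,y_0+\varphi_n(\xi))&=F(\xi',y_0-r)+O(\delta).
\end{align*}
Therefore $\Delta(\xi):=|F(\xi,y_0)-F(\xi,y_0-r)|$ satisfies
\[
\Delta(\xi)\le\|F(T^n\xi,\cdot)-F(T^n\xi',\cdot)\|+\|F(\xi,\cdot)-F(\xi',\cdot)\|+O(\delta).
\]
Given $\eps>0$, a convolution in $x$ produces $\tilde F$, Lipschitz in $x$, with $\int_X\|F-\tilde F\|\le\eps$. Replacing $F$ by $\tilde F$ on the right and using \eqref{eq:jac} and \eqref{eq:marg}, we get
\begin{equation}\label{eq:delta}
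\int_X\Delta\cdot\frac1K\sum_n\1_{B_n}\le2(1+e)\eps+O_\eps(\delta),
\end{equation}
uniformly in $K$.

Let $\tau(\xi)=\liminf_n\mathcal N_n(1)/\mathcal N_n(5)$. This is positive almost everywhere on $X_+$. To see it, apply Hopf's ratio theorem, which is available by Lemma~\ref{lem:rec}, to $X_+\times[-\frac12,\frac12]$ and $X_+\times[-6,6]$, starting from a point of the first set.

Next, $\int\sin^{-2}\pi(x-\vartheta)\,d\mu=\infty$ for almost all $x$ with $\rho(x)>0$. So $D_n/n\to\infty$ almost everywhere on $X_+$, and the last condition in $B_n$ excludes only finitely many $n$. It follows that $\liminf_KK^{-1}\sum_n\1_{B_n}\ge\tau$ on $X_+$. In \eqref{eq:delta}, let $K\to\infty$, then $\delta\to0$, then $\eps\to0$. Fatou's lemma gives $\int_{X_+}\Delta\tau=0$. Hence $\Delta=0$ almost everywhere, for each $y_0$ and $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gen}]
The proof of Lemma~\ref{lem:rec} gives conservativity on almost every fibre with $\rho(x)>0$. Take a countable dense subset of $L^1(\Omega\times\R)$ consisting of bounded functions with bounded support in $y$. For each of its elements $g$, the limiting ratio of the ergodic sums of $g$ and of $e^{-|y|}$ is a bounded invariant function on $X_+\times\R$. By Lemma~\ref{lem:erg}, all these limits are constant on almost every fibre. By Hopf's theorem, such a fibre is ergodic.
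\end{proof}

\section{Proof of Theorem~\ref{th:exp}}

Let $\sigma=\log N$. For $h\ge1$ and an interval of integers $I\subset[0,N)$, put
\begin{gather*}
u_{I,h}(y)=\sum_{n\in I}P_h(y-S_n),\\
f_n(y)=\frac h{\pi(y-S_n+ih)^2},\qquad F_I=\sum_{n\in I}f_n.
\end{gather*}
We omit $I$ when $I=[0,N)$, and unmarked integrals are over $y\in\R$. The function $u_h(y)$ is the occupation density of the walk at resolution $h$. It is harmonic in $(y,h)$, and $|F|=h|\nabla u|$. We will show that $|F|^2$ is on average $u_h/\pi$, even when weighted by $e^{-\lambda u_h}$. This gives a differential equation for the distribution of $u_h$ as $h$ decreases from $N$ to $1$.

Note that $|f_n(y)|=P_h(y-S_n)$ and $f_n(y)=-\frac h\pi\int_0^\infty te^{-ht}e^{it(y-S_n)}dt$. Thus $\int f_m\overline{f_n}=\kappa(S_n-S_m)$, where
\[
\kappa(d)=\frac{2h^2}\pi\int_0^\infty t^2e^{-2ht+itd}\,dt=\frac{4h^2}{\pi(2h-id)^3}.
\]
We have $\kappa\ll h^{-1}$, $\kappa'\ll h^{-2}$, and
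\begin{equation}\label{eq:kappa}
|\kappa(d)|\le P_{2h}(d)\min\Big(1,\frac{2h}{|d|}\Big),\qquad\E\kappa(S_k)=\frac{4h^2}{\pi(2h+|k|)^3}.
\end{equation}

\subsection{Moments}

\begin{lemma}\label{lem:mom}
For $1\le h\le H\le N$ we have
\begin{gather}
\E\int u_h^2\ll N\sigma,\qquad\E\int u_h^3\ll N\sigma^2,\qquad \E\int|F|^2\ll N,\label{eq:m1}\\
\E\int(u_h-u_H)^2\ll N\log\frac{2H}h,\label{eq:m2}\\
\E\int|F_I|^2u_{I,H}\ll|I|\log\Big(2+\frac{|I|}h\Big).\label{eq:m3}
\end{gather}
Moreover, for any partition of $[0,N)$ into intervals,
\begin{equation}\label{eq:m4}
\sum_{I\ne I'}\E\int|F_I|^2|F_{I'}|^2\ll N\sigma.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eq:m2}, a pair of times at distance $k$ contributes at most $P_{2h+k}(0)-P_{h+H+k}(0)$, and the bound follows by summation.

The other integrands are sums of products of kernels $\phi_j(y-S_{n_j})$, $1\le j\le r$, with $n_1\le\dots\le n_r$. Writing $\phi_j(y)=\int\hat\phi_j(t)e^{ity}dt$ and $t_0=t_r=0$, the integral of such a product is
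\[
2\pi\int_{\R^{r-1}}\prod_{j=1}^r\hat\phi_j(t_j-t_{j-1})\exp\Big(i\sum_{j<r}t_j(S_{n_{j+1}}-S_{n_j})\Big)\,dt.
\]
Suppose that $(t_j)$ changes sign at most once on the support of the integrand, which is automatic for $r\le3$. By Proposition~\ref{prop:ind}, the expectation of the exponential is positive, and its sum over $n_1,\dots,n_r\in I$ is
\[
\ll|I|\prod_{j<r}\min(|I|,1+|t_j|^{-1}).
\]
The product of the $\hat\phi_j$ is $\ll\exp(-ch\sum|t_j|)$ for some $c>0$. So each variable $t_j$ contributes a factor $O(\log(2+|I|/h))$. If the first kernel is an $f_n$ or its conjugate, we gain a factor $h|t_1|$, and $t_1$ contributes only $O(1)$. The same holds for the last kernel and $t_{r-1}$. This proves \eqref{eq:m1} and \eqref{eq:m3}.

Now write $f_n^+=f_n$ and $f_n^-=\overline{f_n}$. The same argument gives
\begin{equation}\label{eq:words}
\sum_{0\le n_1\le\dots\le n_4<N}\Big|\E\int f^{w_1}_{n_1}f^{w_2}_{n_2}f^{w_3}_{n_3}f^{w_4}_{n_4}\Big|\ll N\sigma
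\end{equation}
for the words $w={+}{+}{-}{-}$ and $w={+}{-}{-}{+}$ and their conjugates. Indeed, for the first word all $t_j$ are positive, and for the second $t_1>0>t_3$.

The alternating word ${+}{-}{+}{-}$ is not covered, but it can be eliminated. Let $[w]_I$ be the sum of $\prod f_{n_j}^{w_j}$ over $n_1\le n_2\le\cdots$ in $I$, each term being divided by the factorials of the multiplicities of the $n_j$. These are the iterated integrals of the polygonal path with steps $f_n$, so they multiply by shuffling the words \cite{Re}. Put $A_I=[{+}{-}]_I$ and $Q_I=\Im A_I$. Then $\Re A_I=\frac12|F_I|^2$. In the expansion of $(A_I-\overline{A_I})^2$ the alternating words cancel, leaving
\[
Q_I^2=[{+}{-}{-}{+}]_I+[{-}{+}{+}{-}]_I-[{+}{+}{-}{-}]_I-[{-}{-}{+}{+}]_I.
\]
Since $(\sum_IQ_I)^2\ge0$, we have
\[
\frac14\sum_{I\ne I'}|F_I|^2|F_{I'}|^2=\sum_{I\ne I'}\big(\Re(A_I\overline{A_{I'}})-Q_IQ_{I'}\big)\le\sum_{I\ne I'}\Re(A_I\overline{A_{I'}})+\sum_IQ_I^2.
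\]
Only the words allowed in \eqref{eq:words} occur on the right, and \eqref{eq:m4} follows.
\end{proof}

\subsection{Local averages of $|F|^2$}

In this subsection and the next we set
\begin{equation}\label{eq:par}
K=\lceil\sigma^5\rceil,\qquad K\le h\le Ne^{-\sigma^{9/10}},\qquad L=\lfloor Kh\rfloor,\qquad H=K^{21}h.
\end{equation}
All estimates are uniform in $h$. We cut $[0,N)$ into consecutive \emph{pieces} $p$ of length $L$. We group these into \emph{blocks} $b$ of $K^{19}$ pieces, and the blocks into \emph{segments} $I$ of $\lfloor e^{\sigma^{4/5}}\rfloor$ blocks. The last interval of each kind may be shorter. Two pieces are \emph{far} if at least $K^5$ pieces lie between them, and \emph{near} otherwise.

\begin{lemma}\label{lem:far}
We have $\sum_{p,p'\text{ far}}\E\big|\int F_p\overline{F_{p'}}\big|=o(N)$.
\end{lemma}

\begin{proof}
Let $m_p$ be the first element of $p$, let $W=L\sqrt K$, and put
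\[
D(m,n)=-\partial_x(S_n-S_m)=\pi\sum_{m<j\le n}\sin^{-2}\pi(x+j\alpha).
\]
For $A\ge1$ we have
\begin{equation}\label{eq:D}
\PP\big(D(0,n)>An^2\big)+\PP\big(D(0,n)<n^2/A\big)\ll A^{-1/2}.
\end{equation}
For the first term, discard the event that some $x+j\alpha$ lies within $1/(n\sqrt A)$ of $0$, and use Markov's inequality. For the second, the points $x+j\alpha$ are pairwise independent. By Chebyshev's inequality, one of them lies within $\sqrt A/(2n)$ of $0$, except with probability $O(A^{-1/2})$.

Call $p$ \emph{bad} if $D(m_p,m_p+L)>KL^2$ or $D(m_p,m_p+K^5L)<K^9L^2$. Call a time $m\in p$ bad if $p$ is bad or $|S_m-S_{m_p}|>W/3$. Each time is bad with probability $O(K^{-1/2})$.

For far pieces $p<p'$, let $Y=S_{m_{p'}}-S_{m_p}$, and let $\mathcal G$ be the event that neither piece is bad and $|Y|\le W$. Outside $\mathcal G$, each pair $(m,n)\in p\times p'$ contains a bad time or satisfies $|S_n-S_m|>W/3$. By \eqref{eq:kappa}, Cauchy--Schwarz and Lemma~\ref{lem:two}(a), these cases contribute
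\[
\ll\sum_m\E\Big(\Big(\1_{m\text{ bad}}+\frac hW\Big)\sum_nP_{2h}(S_n-S_m)\Big)\ll N\sigma K^{-1/4}=o(N).
\]

On $\mathcal G$ we vary $x$, so as to slide one piece past the other. Write $\int F_p\overline{F_{p'}}=\Gamma(Y)$, where
\[
\Gamma(d)=\sum_{m\in p,\,n\in p'}\kappa\big(d+(S_n-S_{m_{p'}})-(S_m-S_{m_p})\big).
\]
If $x$ moves by at most $\frac1{10}D(m,n)^{-1/2}$, each term of $D(m,n)$ changes by a factor in $[\frac12,2]$. On $\mathcal G$ we have $D:=D(m_p,m_{p'})\ge K^9L^2$, so $2W/D\le2K^{-4}D^{-1/2}$. Hence, for $|s|\le W$, there is $x_s$ with $|x_s-x|\le2W/D$ and $Y(x_s)=Y(x)+s$, in the same arc between poles of $Y$. For fixed $\alpha$ and $s$, the map $x\mapsto x_s$ is injective, with derivative in $[\frac12,2]$. It changes the increments inside $p$ and $p'$ by $O(KL^2W/D)=O(WK^{-8})$, and so changes the function $\Gamma$ uniformly by $O(WK^{-6})$. Changing variables and averaging over $s$, we get
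\[
\E\big(\1_{\mathcal G}|\Gamma(Y)|\big)\ll\E\Big(\1_{|Y|\le2W}\big(W^{-1/2}\|\Gamma\|_2+WK^{-6}\big)\Big).
\]

By Plancherel's formula, $\|\Gamma\|_2^2\ll U_p+U_{p'}$, where
\[
U_p=\int_0^\infty(ht)^4e^{-4ht}\Big|\sum_{n\in p}e^{itS_n}\Big|^4dt.
\]
Expand the fourth power and order the four times. Up to an overall sign, the three increments carry the coefficients $(t,2t,t)$ or $(t,0,\pm t)$. Proposition~\ref{prop:ind} thus bounds the fourth moment by $O(L^2(1+1/t)^2)$, so $\E U_p\ll L^2h$. By Lemma~\ref{lem:two}(a), applied with the kernel $P_W$, the number of $p'$ with $|S_{m_{p'}}-S_{m_p}|\le2W$ has $L^2$-norm $O(\sigma\sqrt K)$. By Cauchy--Schwarz, the events $\mathcal G$ contribute in total
\[
\ll\frac NL\,\sigma\sqrt K\,\big(W^{-1/2}L\sqrt h+WK^{-6}\big)\ll N\sigma K^{-1/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:en}
For each segment $I$, let $w_I:\R\to[0,1]$ be a $(1/H)$-Lipschitz function, which may depend on $(x,\alpha)$. Then, uniformly in these functions,
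\[
\E\int\Big|\sum_Iw_IF_I\Big|^2=\frac1\pi\,\E\int\sum_Iw_I^2u_{I,h}+o(N).
\]
\end{lemma}

\begin{proof}
Let $m^-$ be the first element of the block containing $m$, and put $\eps_m(y)=\min(1,|y-S_{m^-}|/H)$. Then
\[
\E\int\eps_m^2P_h(y-S_m)=\int\min\Big(1,\frac{y^2}{H^2}\Big)P_{h+m-m^-}(y)\ll\frac1K.
\]
Expand the left side, and evaluate the weights multiplying $f_m\overline{f_n}$ at $S_{m^-}$ instead of $y$. By Cauchy--Schwarz and \eqref{eq:m1}, the error is
\[
\ll\sum_m\E\int\eps_mP_h(y-S_m)u_h\ll(N/K)^{1/2}(N\sigma^2)^{1/2}=o(N).
\]
The same replacement on the right costs $O(NK^{-1/2})$.

The left side is now a sum of the $\int F_p\overline{F_{p'}}$ with coefficients in $[0,1]$. Far pairs contribute $o(N)$ by Lemma~\ref{lem:far}. Let $B=K^{19}L$ and $M=(K^5+2)L$. Near pairs lying in different blocks contribute $O(NM^2/(Bh))=o(N)$, and the last block contributes $O(BM/h)=o(N)$.

It remains to show that $\E|Y_b-B/\pi|=o(B)$ for a full block $b$, where $Y_b$ is the sum of $\kappa(S_n-S_m)$ over $m,n\in b$ lying in near pieces. By \eqref{eq:kappa}, since $h\to\infty$, $M/h\to\infty$ and $M/B\to0$, we have $\E Y_b\sim B/\pi$. The sum has $O(BM)$ terms of size $O(1/h)$. By Proposition~\ref{prop:ind}, each is uncorrelated with all but $O(M^2)$ of the others. Hence $\Var Y_b\ll BM^3/h^2\ll B^2/K^2$.
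\end{proof}

\subsection{Main estimate}

\begin{prop}\label{prop:main}
Let $\lambda=\theta/\sigma$ with $\theta>0$ fixed, and let $h$ be as in \eqref{eq:par}. Then
\[
\E\int e^{-\lambda u_h}|F|^2=\frac1\pi\,\E\int e^{-\lambda u_h}u_h+o(N).
\]
\end{prop}

\begin{proof}
Since $|P_H'|\le P_H/H$, the functions $e^{-cu_H}$ and $e^{-cu_{I,H}}$ are $(1/H)$-Lipschitz for every $c>0$. Lemma~\ref{lem:en} with $w_I=e^{-\lambda u_H/2}$ gives the claim with $e^{-\lambda u_H}$ in place of $e^{-\lambda u_h}$. We must bound the effect of this change.

On the right it is at most $\lambda\,\E\int|u_h-u_H|u_h$, which is $o(N)$ by \eqref{eq:m1} and \eqref{eq:m2}. On the left, the set where $|u_h-u_H|\le\sigma^{0.99}$ contributes $o(N)$ by \eqref{eq:m1}. So does the set where $u_H>\sigma^{1.01}$, by \eqref{eq:m3}. The remaining set $\mathcal B\subset\R$ satisfies $\E|\mathcal B|\ll N\sigma^{-1.97}$ by \eqref{eq:m2}. It is enough to prove that
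\begin{equation}\label{eq:goal}
\E\int_{\mathcal B}|F|^2=o(N).
\end{equation}

Let $z=\sigma^{3/4}$, and now take $w_I=\exp(-u_{I,H}/z)$. At each $y$, let $I^*$ be the first segment for which $|F_I(y)|$ is maximal. Split $F=G_1+G_2+G_3$, where
\[
G_1=\sum_Iw_IF_I,\qquad G_2=(1-w_{I^*})F_{I^*},\qquad G_3=\sum_{I\ne I^*}(1-w_I)F_I.
\]

By Lemma~\ref{lem:en} and the Lipschitz bound,
\[
\E\int|G_1|^2\le\sum_I\sum_{m\in I}\E\,w_I(S_m)+o(N).
\]
Let $z'=\frac12\sigma^{4/5}$. For all but $o(N)$ times $m$, the integers in $[m,m+He^{z'}]$ lie in a single segment. For these $m$, Lemma~\ref{lem:two}(b) gives $\E\,w_I(S_m)=o(1)$. Thus $\E\int|G_1|^2=o(N)$.

Next, $|F_I|\le u_{I,h}$, so \eqref{eq:m3} gives
\[
\E\int|G_2|^3\le\sum_I\E\int|F_I|^2u_{I,h}\ll N\sigma^{0.8}.
\]

Finally, on $\mathcal B$ we have $\sum_I(1-w_I)^2\le u_H/z\le\sigma^{0.26}$. By Cauchy--Schwarz and the maximality of $I^*$,
\[
|G_3|^4\le\sigma^{0.52}\Big(\sum_{I\ne I^*}|F_I|^2\Big)^2\le\sigma^{0.52}\sum_{I\ne I'}|F_I|^2|F_{I'}|^2.
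\]
Hence $\E\int_{\mathcal B}|G_3|^4\ll N\sigma^{1.52}$ by \eqref{eq:m4}. H\"older's inequality now gives
\[
\E\int_{\mathcal B}\big(|G_2|^2+|G_3|^2\big)\ll N\sigma^{(1.6-1.97)/3}+N\sigma^{(1.52-1.97)/2}=o(N),
\]
and \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
For $\theta>0$ and $0\le s\le1$, set $\lambda=\theta/\sigma$, $h=N^{1-s}$ and
\[
\Phi_N(\theta,s)=\frac\sigma N\,\Lambda(h),\qquad\Lambda(h)=\E\int(1-e^{-\lambda u_h}).
\]
Since $u$ is harmonic, $h^2\Lambda''(h)=-\lambda^2\,\E\int e^{-\lambda u_h}|F|^2$. In terms of $s$, this reads
\begin{equation}\label{eq:pde}
(\sigma^{-1}\partial_s^2+\partial_s)\Phi_N=-\frac{\theta^2}N\,\E\int e^{-\lambda u_h}|F|^2.
\end{equation}
By \eqref{eq:kappa}, $\Lambda''(h)\ll N\lambda^2h^{-2}$ for all $h\ge1$. As $\Lambda$ is bounded and concave, $\Lambda'$ vanishes at infinity, so $\Lambda'(h)\ll N\lambda^2/h$. Thus $\partial_s\Phi_N\ll\theta^2$. We also have
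\[
\partial_\theta\Phi_N=\frac1N\,\E\int e^{-\lambda u_h}u_h\in[0,1].
\]
The functions $\Phi_N$ are therefore locally equi-Lipschitz.

Let $\Phi$ be any subsequential limit. By \eqref{eq:pde} and Proposition~\ref{prop:main}, it satisfies
\[
\partial_s\Phi+\frac{\theta^2}\pi\,\partial_\theta\Phi=0
\]
in the sense of distributions. (This is the equation for the Laplace exponent of Feller's branching diffusion.) So $\Phi$ is a function of $1/\theta+s/\pi$. Since $u_N\le1/\pi$, we have $\Phi(\theta,0)=\theta$. We conclude that
\begin{equation}\label{eq:lim}
\lim_{N\to\infty}\Phi_N(\theta,1)=\frac\theta{1+\theta/\pi}.
\end{equation}

At $h=1$ we use the telescoping identity
\[
1-e^{-\lambda u_1(y)}=\sum_{0\le m<N}\big(1-e^{-\lambda P_1(y-S_m)}\big)\exp\Big(-\lambda\sum_{m<n<N}P_1(y-S_n)\Big).
\]
By stationarity, it gives
\[
\frac{\Phi_N(\theta,1)}\theta=\frac1N\sum_{0\le M<N}\int P_1(y)\,\E\exp\Big(-\lambda\sum_{n=1}^MP_1(y-S_n)\Big)\,dy+O(\lambda).
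\]
Extending the inner sum to $n\le N$ costs $O(\lambda)$ on average over $M$. By Lemma~\ref{lem:two}(c) and dominated convergence in $y$, we may then replace $P_1(y-\cdot)$ by $\1_J/|J|$. Hence \eqref{eq:lim} becomes
\[
\E\exp\Big(-\theta\,\frac{\#\{n\le N:S_n\in J\}}{|J|\log N}\Big)\longrightarrow\frac1{1+\theta/\pi}.
\]
This is the Laplace transform of the exponential law with mean $1/\pi$.
\end{proof}

\subsection*{Particular case: rational arguments}

We return to the sums $C_\ell(a/q)$ of \cite{BD}.

\begin{corol}\label{cor:rat}
Let $N,q\to\infty$ with $N\le q^{1/4}$. Choose $a\in(\Z/q\Z)^\times$ and $1\le\ell<q-N$ uniformly and independently. Then, for every bounded interval $J$ of positive length,
\[
\frac\pi{|J|\log N}\,\#\big\{n\le N:\ q\,C_{\ell+n}(a/q)-q\,C_\ell(a/q)\in J\big\}
\]
converges in law to an exponential variable of mean $1$.
\end{corol}

\begin{proof}
The increments are $S_n(x_0,\alpha_0)$ with $x_0=\ell a/q$ and $\alpha_0=a/q$. At a cost $o(1)$ in probability, we let $\ell$ run over all residues. Then $x_0$ is uniform on $\frac1q\Z/\Z$ and independent of $\alpha_0$. By M\"obius inversion, the reduced residues are equidistributed in intervals of length $q^{1/10}$. We can thus couple $(x_0,\alpha_0)$ with a uniform $(x,\alpha)$ so that their distance is $O(q^{-9/10})$ with probability $1-o(1)$.

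By \eqref{eq:D}, we may also assume that $D(0,N)\le N^2q^{1/20}$ at $(x,\alpha)$. Each argument $x+j\alpha$ moves by $O(Nq^{-9/10})=o(D(0,N)^{-1/2})$. Hence
\[
S_n(x_0,\alpha_0)-S_n(x,\alpha)\ll N^3q^{-17/20}\le q^{-1/10}\qquad(n\le N).
\]
The expected number of $n\le N$ with $S_n(x,\alpha)$ that close to an endpoint of $J$ is $o(1)$. The result follows from Theorem~\ref{th:exp}.
\end{proof}

\end{document}
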